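\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
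\newcommand{\VV}{\mathbb V}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}

\begin{document}

\title[Torsion in the Grothendieck ring modulo $\LL-1$]{Modular curves and torsion in the Grothendieck ring of varieties modulo $\LL-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for any field $K$ of characteristic zero, every finite abelian group embeds into $K_0(\cV_K)/(\LL-1)$, the ring in which motivic Serre invariants take their values. Our torsion classes are differences of two genus one fibrations with the same Jacobian. To detect them, we use quantum cohomology to construct homomorphisms from $K_0(\cV_\CC)/(\LL-1)$ to complex abelian varieties. One of these sends our class to a difference of two cusps in the Jacobian of the modular curve $X_1(p)$.
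\end{abstract}

\maketitle

\section{Introduction}

All fields in this paper have characteristic zero. The \textit{Grothendieck ring of varieties} $K_0(\cV_K)$ over a field $K$ is generated by the classes $[X]$ of separated $K$-schemes of finite type, with the relations $[X]=[Z]+[X\setminus Z]$ for closed $Z\subset X$ and $[X][Y]=[X\times Y]$. We write $\LL$ for the class of the affine line, and $K_0(\cV_S)$ for the analogous ring over a base variety $S$.

Two quotients of this ring are in common use. The first is completely understood.

\begin{theorem}[{\cite{LL}}]\label{thm:LL}
The group $K_0(\cV_\CC)/(\LL)$ is free abelian, with a basis indexed by the stable birational classes of irreducible complex varieties.
\end{theorem}

The second is $K_0(\cV_K)/(\LL-1)$. It is the target of the motivic Serre invariant of F.~Loeser and J.~Sebag \cite{LS}. The categorical measure of A.~Bondal, M.~Larsen and V.~Lunts \cite{BLL} factors through it. So does the count of Hodge atoms of L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu \cite{KKPY}, which takes values in a free abelian group. One might therefore hope for an analogue of Theorem \ref{thm:LL}, with a basis consisting of some sufficiently refined kind of atoms.

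The existence of torsion in $K_0(\cV_K)$ itself was asked about in \cite[Question 1.2(c)]{LSZ}. It was recently established by E.~Becerra and E.~Lupercio \cite{BL}, building on a relation due to Ganz. They found elements of every finite order which survive in $K_0(\cV_K)[\LL^{-1}]$, in the Grothendieck ring of stacks, and in the dimensional completion. By Theorem \ref{thm:LL}, no torsion class survives modulo $\LL$. The classes of \cite{BL} do not survive modulo $\LL-1$ either, since they are multiples of a polynomial in $\LL$ which vanishes at $1$ (see \cite[(2.1), (3.3)]{BL}). This leaves the following case of the torsion problem.

\begin{question}\label{question}
Is $K_0(\cV_K)/(\LL-1)$ torsion-free?
\end{question}

We show that the answer is negative over every field of characteristic zero.

\begin{theorem}\label{thm:main}
Every finite abelian group embeds into the additive group of $K_0(\cV_K)/(\LL-1)$.
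\end{theorem}

In particular, no invariant with values in a torsion-free group can describe this ring. Theorem \ref{thm:main} comes from the following examples.

\begin{theorem}\label{thm:examples}
Let $p\geq 11$ be a prime and let $J_1(p)$ be the Jacobian of the modular curve $X_1(p)$. There exist smooth projective varieties $X^{(1)}$, $X^{(2)}$ over $\QQ$, fibered in genus one curves over a common base, with the following properties.
\begin{itemize}
\item[(a)] The class $[X^{(1)}]-[X^{(2)}]$ has finite order in $K_0(\cV_\QQ)/(\LL-1)$.
\item[(b)] There is a group homomorphism
\[
\mu\colon K_0(\cV_\CC)/(\LL-1)\longrightarrow J_1(p)(\CC)
\]
which sends this class to $[c_1-c_2]$, where $c_1$ is a cusp and $c_2\neq c_1$ is its image under the diamond operator $\langle 2\rangle$.
\end{itemize}
\end{theorem}

For instance, $p=11$ gives a torsion class whose order is divisible by $5$.

If $C$ is the generic fiber of $X^{(1)}$, then the generic fiber of $X^{(2)}$ is $\Pic^2(C)$. Part (a) follows from a linear relation among the classes of the curves $\Pic^k(C)$. This is the relation given by the flips of M.~Thaddeus \cite{Th} in genus one, and we prove it directly. Relations of this kind for curves of degree five were found by E.~Shinder and Z.~Zhang \cite{SZ}.

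The main difficulty is part (b). As in \cite{KKPY}, we start from H.~Iritani's decomposition of the quantum cohomology of a blow-up \cite{Ir}. Counting the local factors of quantum cohomology cannot detect torsion, so we use their moduli instead. Suppose that we have a rule which attaches a point of an abelian variety $J$ to each local algebra. Adding these points over all the factors gives a point of $J$ over a field of Novikov series. Since $J$ contains no rational curves, this point has the same limit in every direction of the ample cone. We show that this limit is additive under blow-ups (Theorem \ref{thm:measure}).

It then remains to find varieties whose quantum cohomology algebra determines a point of $X_1(p)$. The modularity of curve counts on genus one fibrations with a multisection is familiar in the physics literature, where different torsors under one Jacobian appear at different cusps; see T.~Schimannek \cite{Sch}. We prove the formula that we need in Proposition \ref{prop:threefold}.

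Section \ref{sec:measures} constructs the measures. Section \ref{sec:curves} proves the relation behind part (a). In Section \ref{sec:nonvanishing} we construct the varieties and prove Theorem \ref{thm:examples}. In Section \ref{sec:applications} we deduce Theorem \ref{thm:main} and a consequence for Serre invariants. We do not determine the exact order of $[X^{(1)}]-[X^{(2)}]$, and our method says nothing in positive characteristic.

\section{Measures with values in abelian varieties}\label{sec:measures}

In this section all varieties are complex, and $J$ is a fixed abelian variety with a projective embedding.

\subsection{Marked algebras}
A \textit{marked algebra} over a field is a finite-dimensional commutative algebra $A$ together with an element $E\in A$.

\begin{definition}\label{def:invariant}
A \textit{$J$-valued invariant} is a rule $\alpha$ which assigns a point $\alpha(A,E)\in J(\Omega)$ to every isomorphism class of local marked algebras over an algebraically closed field $\Omega\supset\CC$, such that:
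\begin{enumerate}
\item $\alpha(A,\lambda E+\lambda')=\alpha(A,E)$ for $\lambda\in\Omega^\times$ and $\lambda'\in\Omega$;
\item $\alpha$ commutes with all $\CC$-embeddings $\Omega\to\Omega'$.
\end{enumerate}
\end{definition}

For an arbitrary marked algebra over a field $F\supset\CC$, let $\alpha(A,E)$ be the sum of the values of $\alpha$ on the local factors of $A\otimes_F\overline F$. By (2) this point is Galois invariant, so it lies in $J(F)$. The extended rule is additive on products of algebras and commutes with field extensions.

\subsection{Quantum cohomology}
Let $X$ be smooth, connected and projective. Let $H(X)$ be its even cohomology with complex coefficients, with a basis $\phi_i\in H^{2d_i}(X)$. Put $t=\sum_{d_i\geq2}t_i\phi_i$, and give the variable $t_i$ the positive \textit{weight} $d_i-1$. Let $\NE(X)$ be the monoid of effective classes in $H_2(X,\ZZ)/\text{torsion}$. Formal sums $\sum_{\beta\in\NE(X)}f_\beta(t)Q^\beta$ with polynomial coefficients $f_\beta$ form an integral domain
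\[
R_X=\CC[t][[\NE(X)]].
\]
The degree of a monomial $Q^\beta t^I$ is $c_1(X)\cdot\beta$ minus the weight of $t^I$. We write $R_X^{\mathrm{gr}}\subset R_X$ for the subring spanned by the homogeneous elements.

The big quantum product and the Euler element are given by
\[
\int_X(x\star y)\,z=\sum_{\beta,m}\frac{Q^\beta}{m!}\langle x,y,z,t,\dots,t\rangle_{0,m+3,\beta},
\qquad E=c_1(X)+\sum_{d_i\geq2}(1-d_i)t_i\phi_i .
\]
By the dimension axiom, the coefficient of $\phi_l$ in $\phi_i\star\phi_j$ is homogeneous of degree $d_i+d_j-d_l$. We thus obtain a marked algebra $A_X=(H(X)\otimes\Frac R_X,\star,E)$, which is defined over $R_X^{\mathrm{gr}}$.

Let $\omega$ be a real ample class and let $f=\sum f_\beta Q^\beta$ be a nonzero vector with entries in $R_X$. The \textit{initial form} $\mathrm{in}_\omega f$ is the finite sum of those nonzero terms $f_\beta Q^\beta$ for which $\omega\cdot\beta$ is minimal.

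\begin{lemma}\label{lem:sp}
For every $P\in J(\Frac R_X)$ there is a point $\spec(P)\in J(\CC)$ with the following property. For any vector $f$ of homogeneous coordinates of $P$ with entries in $R_X$, and any real ample class $\omega$, one has $\mathrm{in}_\omega f=g\cdot c$. Here $g\in\CC[t][\NE(X)]$, and $c$ is a constant vector representing $\spec(P)$.
\end{lemma}

\begin{proof}
The vector $\mathrm{in}_\omega f$ satisfies the homogeneous equations of $J$. So it defines a point of $J$ over a purely transcendental extension of $\CC$. Such a point is constant; call it $P_\omega$. It does not depend on $f$, because initial forms are multiplicative.

Only finitely many effective classes have bounded $\omega$-degree. Moreover, given $\varepsilon>0$, for $\omega'$ close to $\omega$ we have $|(\omega'-\omega)\cdot\beta|\leq\varepsilon\,\omega\cdot\beta$ on all of $\NE(X)$. Hence for $\omega'$ close to $\omega$ every term of $\mathrm{in}_{\omega'}f$ is a term of $\mathrm{in}_\omega f$, and $P_{\omega'}=P_\omega$. The ample cone is connected, so $P_\omega$ does not depend on $\omega$.
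\end{proof}

For a $J$-valued invariant $\alpha$ we put
\[
\mu_\alpha(X)=\spec\bigl(\alpha(A_X)\bigr)\in J(\CC).
\]

\begin{theorem}\label{thm:measure}
The assignment $X\mapsto\mu_\alpha(X)$ extends to a group homomorphism $\mu_\alpha\colon K_0(\cV_\CC)/(\LL-1)\to J(\CC)$.
\end{theorem}

\subsection{Blow-ups}
Let $\varphi\colon\widetilde X\to X$ be the blow-up along a smooth connected subvariety $Z$ of codimension $r\geq2$. Let $u=\sum u_i\phi_i$ be the general element of $H(\widetilde X)$, now with variables in all even degrees, and put $S=\CC[[u]][[\NE(X)]]$. Let $Y$ be one of $X,Z,\widetilde X$, with its map $j$ to $X$. For $\sigma\in H(Y)\otimes S$, with components $\sigma^{0},\sigma^{2},\sigma^{\geq4}$ in the indicated cohomological degrees, consider the substitution
\[
\rho_\sigma\colon\quad Q^\beta\mapsto Q^{j_*\beta}e^{\sigma^2\cdot\beta},\qquad t\mapsto\sigma^{\geq4}.
\]
For $Y=X$ or $Z$, the map $j_*$ has finite fibers on $\NE(Y)$, so $\rho_\sigma$ is a homomorphism $R_Y\to S$.

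For $Y=\widetilde X$ we only use $\sigma=u$. The classes with a given image under $\varphi_*$ have the form $\beta_0+i\ell$, where $\ell$ is a line in a fiber of $\varphi$, and $c_1(\widetilde X)\cdot\ell=r-1>0$. Therefore:
\begin{equation}\label{eq:weight}
\parbox{0.8\textwidth}{among the monomials $Q^{\beta_0+i\ell}t^I$ of a fixed degree, the weight of $t^I$ is a strictly increasing function of $i$.}
\end{equation}
So $\rho_u$ is defined on $R^{\mathrm{gr}}_{\widetilde X}$. It is injective, since exponentials of distinct linear forms are linearly independent.

In all three cases, let $A_Y(\sigma)$ be the marked algebra over $\Frac S$ obtained by applying $\rho_\sigma$ to the structure constants and to $E$, and adding $\sigma^0$ to $E$. By the string and divisor equations, this is the quantum cohomology of $Y$ at the point $\sigma$.

\begin{theorem}[{\cite[Theorems 1.1 and 5.18]{Ir}}]\label{thm:iritani}
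There are $\tau\in H(X)\otimes S$ and $\varsigma_1,\dots,\varsigma_{r-1}\in H(Z)\otimes S$ such that the Jacobian matrix of $(\tau,\varsigma_1,\dots,\varsigma_{r-1})$ with respect to $u$ is invertible at $Q=u=0$, and such that, as marked algebras,
\[
A_{\widetilde X}(u)\cong A_X(\tau)\times\prod_{i=1}^{r-1}A_Z(\varsigma_i).
\]
\end{theorem}

\begin{remark}
Iritani decomposes the quantum $D$-module. Setting $z=0$ in his theorem decomposes the algebra together with its Euler element. We have also set the odd variables equal to $0$, and his additional variable $\mathfrak q$ and its roots equal to $1$. The latter is allowed because his series are homogeneous and $\mathfrak q$ has nonzero degree, so that the coefficient of each $Q^\beta u^I$ is a monomial in a root of $\mathfrak q$.
\end{remark}

\begin{proposition}\label{prop:blowup}
One has $\mu_\alpha(\widetilde X)=\mu_\alpha(X)+(r-1)\mu_\alpha(Z)$.
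\end{proposition}

\begin{proof}
Choose a real ample class $\omega$ on $X$ which is injective on $\NE(X)$. Order the monomials $Q^\beta u^I$ of $S$ first by $\omega\cdot\beta$, then by weight, and then lexicographically. Here the variables $u_i$ with $d_i\leq1$ have weight $0$. This is a well-ordering compatible with multiplication, so it defines a valuation on $\Frac S$ with residue field $\CC$. Since $J$ is proper, we obtain a group homomorphism
\[
\red\colon J(\Frac S)\to J(\CC).
\]
It sends a vector with entries in $S$ to the vector of coefficients of the smallest monomial that occurs in it. By Theorem \ref{thm:iritani}, it suffices to show that $\red\alpha(A_Y(\sigma))=\mu_\alpha(Y)$ for each of the algebras appearing there.

\smallskip
\textit{Step 1. The case $Y=X$ or $Z$.}
The class $\omega$ is ample on $Y$. Let $f\in R_Y$ be nonzero, with initial form $\sum g_\beta(t)Q^\beta$ of $\omega$-degree $w$, and put $\bar\sigma=\sigma|_{Q=0}$. All terms of $\rho_\sigma(f)$ have $\omega$-degree at least $w$, and the part of degree $w$ is
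\[
\sum_\beta g_\beta(\bar\sigma^{\geq4})\,e^{\bar\sigma^2\cdot\beta}\,Q^{j_*\beta}.
\]
By the condition on the Jacobian, the components of $\bar\sigma-\bar\sigma(0)$ are part of a coordinate system of $\CC[[u]]$. So this sum is nonzero, and $\rho_\sigma$ is injective. It follows that $\alpha(A_Y(\sigma))=\rho_\sigma(\alpha(A_Y))$. Now apply the same computation to a coordinate vector of $\alpha(A_Y)$. Its initial form is $g\cdot c$ by Lemma \ref{lem:sp}, so $\red\alpha(A_Y(\sigma))=\spec\alpha(A_Y)$.

\smallskip
\textit{Step 2. The case $Y=\widetilde X$.}
The point $P=\alpha(A_{\widetilde X})$ has a coordinate vector $f$ with entries in $R^{\mathrm{gr}}_{\widetilde X}$, and $\alpha(A_{\widetilde X}(u))=\rho_u(P)$. Let $\lambda\in\CC^\times$ act on $R^{\mathrm{gr}}_{\widetilde X}$ through the grading. This transforms our marked algebra $(A,E)$ into one isomorphic to $(A,\lambda E)$, via $\phi_i\mapsto\lambda^{d_i}\phi_i$. So the action fixes $P$. Hence all the homogeneous components of $f$ are proportional to $f$, and we may assume that $f$ is homogeneous.

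Among the classes occurring in $f$, take those for which $\omega\cdot\varphi_*\beta$ is minimal. They have the form $\beta_0+i\ell$. Let $\beta$ be the one with the least $i$. By \eqref{eq:weight}, the smallest monomial of $\rho_u(f)$ comes from $f_\beta Q^\beta$, and its coefficient is one of the coefficients of $f_\beta$.

On the other hand, let $D$ be the exceptional divisor. For small $\varepsilon>0$ the class $\beta$ minimizes the ample class $\varphi^*\omega-\varepsilon D$ on the support of $f$. Indeed, $-D\cdot\ell=1$. Also, if $\varphi^*\omega-\varepsilon_0D$ is ample, then $\varphi^*\omega-\varepsilon D\geq(1-\varepsilon/\varepsilon_0)\varphi^*\omega$ on effective classes, which excludes the classes of larger $\varphi^*\omega$-degree. By Lemma \ref{lem:sp}, every nonzero coefficient of $f_\beta$ represents $\spec(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
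Keep the notation above. Blow up $X\times\PP^1$ along $Z\times\{0\}$ and then along the strict transform of $Z\times\PP^1$. The same variety is obtained by first blowing up $Z\times\PP^1$ and then $D\times\{0\}$, since both are the blow-up of the product of the ideals of $Z\times\{0\}$ and $Z\times\PP^1$. Comparing the two by Proposition \ref{prop:blowup}, we get $\mu_\alpha(D)=r\mu_\alpha(Z)$. Hence
\[
\mu_\alpha(\widetilde X)-\mu_\alpha(D)=\mu_\alpha(X)-\mu_\alpha(Z).
\]
By F.~Bittner's theorem \cite{Bi}, the group $K_0(\cV_\CC)$ is generated by the smooth connected projective varieties, subject to exactly these relations. So $\mu_\alpha$ extends to it. Taking $X=Z\times\PP^2$ gives $\mu_\alpha(Z\times\PP^1)=2\mu_\alpha(Z)$, so $\mu_\alpha$ vanishes on the ideal $(\LL-1)$.
\end{proof}

\section{Classes of genus one curves}\label{sec:curves}

From now on, $p=2h+1\geq11$ is a prime. We will repeatedly use the following consequence of spreading out and noetherian induction (see \cite{NS}). An element of $K_0(\cV_S)$ is zero, or lies in $(\LL-1)$, if this holds over the residue field of every point of $S$. In particular, a morphism which is bijective on geometric points induces an equality of classes.

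A \textit{polarized curve} over a field $F$ is a pair $(C,D)$. Here $C$ is, geometrically, a smooth curve of genus one or a cycle of $r\geq1$ rational curves, and $D$ is an ample effective divisor of degree $p$ in the smooth locus.

Let $k$ be prime to $p$. A torsion-free sheaf $\cF$ of rank one with $\chi(\cF)=k$ is \textit{stable} if
\[
\chi(\cF|_I/\text{torsion})>k\deg(D|_I)/p
\]
for every nonempty proper geometric subcurve $I$. The right-hand side is never an integer. So the stable sheaves have a projective moduli space $C^{(k)}$, and the same is true in families \cite{Si}. If $C$ is smooth, then $C^{(k)}=\Pic^k(C)$.

\begin{proposition}\label{prop:smooth}
There is an integer $m>0$, depending only on $p$, such that $m([C^{(1)}]-[C^{(2)}])\in(\LL-1)$ for every smooth polarized curve.
\end{proposition}

\begin{proof}
Put $z_i=[\Sym^iC]$ and $Z(T)=\sum_{i\geq0}z_iT^i$. Define $w_i\in K_0(\cV_F)$ by
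\begin{equation}\label{eq:w}
Z(T)\sum_{i\geq1}w_iT^i=\sum_{j\geq1}z_j[\PP^{j-1}]T^j .
\end{equation}

\smallskip
\textit{Step 1. Let $M$ be a line bundle of degree $2l+1>0$ on $C$, defined over an extension of $F$. Let $U(M)\subset\PP\Ext^1(M,\cO)=\PP^{2l}$ be the locus of stable extensions. Then $[U(M)]=[\PP^{2l}]-\sum_{i=1}^lw_i$.}

The maximal destabilizing subbundle of an unstable nonsplit extension is $M(-A_0)$, for an effective divisor $A_0$ of some degree $i$ with $1\leq i\leq l$. Let $W_i\subset\PP^{2l}$ be the corresponding stratum. For $1\leq j\leq l$, consider the pairs $(x,A)\in\PP^{2l}\times\Sym^jC$ such that $M(-A)\to M$ lifts to the extension $x$.

For fixed $A$, these $x$ form the projectivization of the $j$-dimensional kernel of $H^1(M^{-1})\to H^1(M^{-1}(A))$. For fixed $x$, a lift exists if and only if $x$ is unstable and $A\geq A_0$. Hence $z_j[\PP^{j-1}]=\sum_{i=1}^j[W_i]z_{j-i}$, which gives $[W_i]=w_i$. The same description shows that $\dim W_i\leq2i-1$, so $U(M)$ is nonempty.

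\smallskip
\textit{Step 2. One has $\sum_{i=1}^hi(p-3i)[C^{(i)}]\in(\LL-1)$.}

Let $M=\cO(D)$. A rational point of $U(M)$ gives a stable bundle $\cE$ of rank two with determinant $M$, and $h^0(\cE)=p$. The zero divisor $A$ of a nonzero section of $\cE$ has degree at most $h$. A stable bundle of rank two and odd degree is determined by its determinant \cite{At}, and it has only scalar automorphisms. So the points of $\PP H^0(\cE)$ with zero divisor $A$ correspond bijectively to the points of $U(M(-2A))$. By Step 1 and \eqref{eq:w},
\[
[\PP^{2h}]=\sum_{i=0}^hz_i\Bigl([\PP^{2h-2i}]-\sum_{j=1}^{h-i}w_j\Bigr)
=[\PP^{2h}]+\sum_{i=1}^hz_i\bigl([\PP^{2h-2i}]-[\PP^{i-1}]\bigr).
\]
For $1\leq i\leq h$ the integers $i$ and $p$ are coprime, so $C$ has a point over every residue field of $\Pic^i(C)$. Hence the fibers of $\Sym^iC\to\Pic^i(C)$ are projective spaces, and $z_i=[\PP^{i-1}][C^{(i)}]$. Setting $\LL=1$ proves the claim.

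\smallskip
\textit{Step 3. Conclusion.}

The curve $C^{(k)}$ depends only on the image of $k$ in $\Delta=(\ZZ/p)^\times/\{\pm1\}$. It is polarized by the pushforward of $D$ under $x\mapsto\cO(kx)$, and $(C^{(k)})^{(i)}\cong C^{(ki)}$. Apply Step 2 to all these curves. We find that the additive map $\ZZ[\Delta]\to K_0(\cV_F)/(\LL-1)$ given by $[k]\mapsto[C^{(k)}]$ kills the ideal generated by
\[
\Theta=\sum_{i=1}^hi(p-3i)[i]=p^2\sum_{i=1}^h\bigl(B_2(i/p)-B_2(2i/p)\bigr)[i].
\]
Here $B_2$ is the Bernoulli polynomial. For a nontrivial character $\chi$ of $\Delta$ we get
\[
\chi(\Theta)=-p\,(1-\bar\chi(2))\,L(-1,\chi),
\]
and $L(-1,\chi)\neq0$ because $\chi$ is even. So every character that kills $\Theta$ also kills $[1]-[2]$. Therefore $[1]-[2]\in\Theta\,\QQ[\Delta]$.
\end{proof}

\begin{proposition}\label{prop:singular}
For a singular polarized curve, $[C^{(1)}]=[C^{(2)}]$ in $K_0(\cV_F)$.
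\end{proposition}

\begin{proof}
Number the geometric components cyclically by $\ZZ/r$, and let $a_i>0$ be the degrees of $D$ on them. Let $k\in\{1,2\}$.

A stable sheaf is indecomposable, so it fails to be locally free at no more than one node. If it fails at a given node, it is a line bundle on the chain obtained by normalizing that node. It is then stable exactly when its degree on each proper initial subchain $I$ is $\lfloor k\deg(D|_I)/p\rfloor$. So the locus of such sheaves is isomorphic to the scheme of nodes of $C$, for both values of $k$.

The rest of $C^{(k)}$ is the union of the components $\Pic^d(C)$, where $d$ runs over the set $\Sigma_k$ of stable multidegrees. We claim that
\begin{equation}\label{eq:sigma}
\Sigma_k\to\ZZ/r,\qquad d\mapsto\textstyle\sum_i i\,d_i,
\end{equation}
is a bijection. Write $d_i-ka_i/p=v_i-v_{i-1}$, with real numbers $v_i$ defined up to a common shift. The $v_i$ are distinct modulo $\ZZ$, and their differences modulo $\ZZ$ do not depend on $d$. Stability means that $|v_i-v_j|<1$ for all $i,j$. There are thus $r$ solutions, and they are permuted cyclically by adding $1$ to the smallest $v_i$. This operation decreases \eqref{eq:sigma} by $1$, which proves the claim.

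Let $\Gamma$ be the image of the Galois group in the dihedral group of automorphisms of the dual graph. It preserves the $a_i$, whose sum is the odd prime $p$. So $\Gamma$ contains a nontrivial rotation only if $r=p$, and every reflection in $\Gamma$ fixes a component with $a_i$ odd. If $\Gamma$ contains a reflection, we choose the numbering so that it contains $\varrho\colon i\mapsto-i$ and $a_0$ is odd.

Under \eqref{eq:sigma}, $\varrho$ acts by $-1$, and the rotation by $1$ acts by adding $k$. We therefore have a $\Gamma$-equivariant bijection $\Sigma_1\to\Sigma_2$. It is the identity of $\ZZ/r$ if $r<p$, and multiplication by $2$ if $r=p$. All stabilizers are trivial or conjugate to $\langle\varrho\rangle$.

It remains to compare corresponding components, as torsors under the torus $G=\Pic^0(C)$ over their common field of definition $F'$. If the stabilizer is trivial, then $G$ is split over $F'$ and both torsors are trivial. Suppose that it is $\langle\varrho\rangle$. The map $d\mapsto[\Pic^d]\in H^1(F',G)$ is a homomorphism on the $\varrho$-invariant multidegrees. It kills the norms $d+\varrho d$, by Hilbert's Theorem 90, and it kills the multidegree of $D$. So it is zero if $r$ is odd, and depends only on the parity of $d_{r/2}$ if $r$ is even. In the latter case the value of \eqref{eq:sigma} is $d_{r/2}\cdot r/2$, which determines this parity. Hence the two torsors are isomorphic.
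\end{proof}

\begin{corollary}\label{cor:torsion}
Consider a family of polarized curves over a $\QQ$-variety $B$, and let $X^{(k)}\to B$ be the relative moduli spaces. Then $[X^{(1)}]-[X^{(2)}]$ has finite order in $K_0(\cV_\QQ)/(\LL-1)$.
\end{corollary}

\begin{proof}
Apply Propositions \ref{prop:smooth} and \ref{prop:singular} at every point of $B$.
\end{proof}

\section{Nonvanishing theorem}\label{sec:nonvanishing}

Cohomology and Gromov--Witten invariants are always taken over $\CC$.

\subsection{Eisenstein series}
We regard the noncuspidal points of $X_1(p)$ as homothety classes of pairs $(\Lambda,\chi)$, where $\Lambda\subset\CC$ is a lattice and $\chi\colon\Lambda\to\CC^\times$ is a character of order $p$. The diamond operator $\langle k\rangle$ replaces $\chi$ by $\chi^k$.

Put $\Lambda_\tau=\ZZ\tau+\ZZ$, $\chi_0(c\tau+d)=e^{2\pi id/p}$ and $q=e^{2\pi i\tau}$. As $q\to0$, the point $(\Lambda_\tau,\chi_0^k)$ tends to a cusp $c_k$, with local parameter $q^{1/p}$. This defines a point
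\[
x_k\in X_1(p)\bigl(\CC[[q^{1/p}]]\bigr).
\]

For $1\leq a\leq h$ consider the weight four form
\[
\mathsf G_a(\Lambda,\chi)=\frac{6}{(2\pi)^4}\sum_{0\neq w\in\Lambda}\frac{\chi(w)^a}{w^4}.
\]
The Lipschitz summation formula gives $\mathsf G_a(\Lambda_\tau,\chi_0^k)=G_{\{ka/p\}}(q)$. Here $\{\cdot\}$ is the fractional part, and for $0<\theta<1$ and $\theta'=1-\theta$ we put
\[
G_\theta(q)=\frac1{120}-\frac{\theta^2\theta'^2}{4}
+\sum_{m\geq1}\sum_{j\geq0}\Bigl((j+\theta)^3q^{m(j+\theta)}+(j+\theta')^3q^{m(j+\theta')}\Bigr).
\]
Let $W$ be the quotient of $\CC^h$ by the line spanned by $(1,\dots,1)$.

\begin{lemma}\label{lem:birational}
The vector $(\mathsf G_1,\dots,\mathsf G_h)$ defines a morphism $\gamma\colon X_1(p)\to\PP(W)$ which is birational onto its image.
\end{lemma}

\begin{proof}
Let $\Lambda_0=\ker\chi$, choose $w_0$ with $\chi(w_0)=e^{2\pi i/p}$, and let $T_b$ be the sum of $w^{-4}$ over the nonzero $w\in bw_0+\Lambda_0$. Up to a constant factor,
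\[
\mathsf G_a=T_0+\sum_{b=1}^h2\cos(2\pi ab/p)\,T_b .
\]
The matrix $(2\cos(2\pi ab/p))$ has row sums $-1$, and it is invertible because Gauss sums are nonzero. So we may replace $(\mathsf G_a)$ by $(T_1,\dots,T_h)$.

For $1\leq b\leq h$ we have $T_b=\wp(bw_0)^2-g_2/12$, where $\wp$ and $g_2$ belong to $\Lambda_0$. At a noncuspidal point the numbers $\wp(bw_0)$ are distinct. They remain distinct at the cusps $c_k$, where they become $(\pi/p)^2(\sin^{-2}(\pi bw_0/p)-1/3)$ with $w_0\in\ZZ$ prime to $p$. So at all these points no three of the $T_b$ coincide.

At the other $h$ cusps we may take $\Lambda_0=\ZZ p\tau+\ZZ$ and $w_0=k\tau$, with local parameter $q$. For $k=1$ we have $T_b=\frac{(2\pi)^4}{6}q^b+O(q^{b+1})$, and changing $k$ permutes the $T_b$. So these cusps map to the $h$ distinct points of $\PP(W)$ given by the coordinate vectors.

The first coordinate vector has $T_2=T_3=T_4$. It therefore has exactly one preimage. There $(T_2-T_3)/(T_1-T_3)=q+O(q^2)$, so the map is unramified. Hence it has degree one onto its image.
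\end{proof}

\subsection{Vertical quantum products}
Let $\pi\colon Y\to B$ be a flat projective family of curves, with $Y$ and $B$ smooth and proper. We allow $B$ to be a Deligne--Mumford stack. Let $\eta$ be a relatively ample rational divisor class. The \textit{vertical product} $\circ$ is the small quantum product in which one keeps only the genus zero maps into fibers of $\pi$, and weights the class $\beta$ by $q^{\eta\cdot\beta}$. It has two standard properties.

First, all the evaluation maps have the same composition with $\pi$. So $\circ$ is $H^*(B)$-bilinear, and in particular $\pi^*b\circ y=\pi^*b\cup y$.

Second, let $g\colon S\to B$ be a morphism with $S$ smooth and proper, such that $Y_S=Y\times_BS$ is smooth. The spaces of vertical stable maps to $Y_S$ are the base changes of those for $Y$. The relative cotangent complex of $Y_S\to Y$ is pulled back from that of $g$, and $R\Gamma(\cO)=\CC$ on a curve of genus zero. So the obstruction theories are compatible over $g$, and the virtual classes correspond under $g^!$ by \cite[Theorem 1]{KKP}. In particular, $H^*(Y)\to H^*(Y_S)$ is a homomorphism for $\circ$.

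We call a family of nodal curves over a smooth base \textit{transverse} if, at each point, the smoothing parameters of the nodes are part of a regular system of parameters. Its total space is then smooth.

Let $\cN\cong\overline{\cM}_{1,2}$ be the moduli stack of stable genus one curves with two points $s,s'$ of weight $1/2$ \cite{Ha}. The two points may coincide. All of these curves are irreducible, except for one, which has automorphism group $\ZZ/2$. It is a cycle of two components, one containing $s$ and the other containing $s'$.

\begin{proposition}\label{prop:threefold}
There is a series $H(q)\in\QQ[[q]]$ with the following property. Let $S$ be a smooth projective surface and $S\to\cN$ a morphism of degree $2\nu>0$, such that the induced family $\pi\colon Y\to S$ is transverse. Let $0<\theta<1$ be rational, and let $\eta=\theta s+\theta's'+\pi^*b$ be a class with $\pi_*(\eta^2)=0$. Then
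\[
\int_Y\eta\circ\eta\circ\eta=\nu\bigl(G_\theta(q)+H(q)\bigr).
\]
\end{proposition}

\begin{proof}
We first compute the classical term. Let $\lambda$ be the Hodge class on $S$, and let $\delta$ be the divisor where $s=s'$. On $\overline{\cM}_{1,2}$ one has $\lambda^2=0$ and $\lambda\delta=-\delta^2=1/24$. So on $S$ we have $\lambda\delta=-\delta^2=\nu/12$. Both sections have normal bundle $-\lambda$. Put $\eta_0=\theta s+\theta's'$ and $v=\theta\theta'$. Then
\[
\eta_0^3=-3v\,\lambda\delta,\qquad
\kappa:=\pi_*(\eta_0^2)=-(1-2v)\lambda+2v\delta,\qquad
\kappa^2=4(v^2-v)\lambda\delta .
\]
Since $\eta=\eta_0-\pi^*\kappa/2$, we get
\[
\eta^3=\eta_0^3-\tfrac34\kappa^2=-3v^2\lambda\delta=-\nu\,\theta^2\theta'^2/4 .
\]

The canonical class of $Y$ is pulled back from $S$, so vertical unpointed maps of genus zero have virtual dimension zero. Let $N_{d,d'}$ be the sum of the genus zero invariants over the vertical classes of degrees $d,d'$ on $s,s'$. By the divisor equation, the quantum correction is
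\[
\sum_{(d,d')\neq(0,0)}N_{d,d'}(\theta d+\theta'd')^3q^{\theta d+\theta'd'} .
\]
By base change from $\cN$, the numbers $N_{d,d}/\nu$ do not depend on $S$. So the terms with $d=d'$ give $\nu$ times a series that depends neither on $S$ nor on $\theta$.

There are $\nu$ reducible fibers $C\cup C'$, where $C$ meets $s$ and $C'$ meets $s'$. By transversality, the normal bundle of $C$ is $\cO(-n_1)\oplus\cO(-n_2)$, where $n_1,n_2$ are the two nodes. So $C$ is a $(-1,-1)$-curve, and the same holds for $C'$. The multiple cover formula \cite{Vo} gives $N_{m,0}=N_{0,m}=\nu/m^3$ for $m>0$.

The map from $Y$ to its Weierstrass model with origin $s'$ contracts exactly the curves $C$. Inversion on that model induces a birational involution of $Y$. Modulo pullbacks from $S$, it fixes $s'$ and sends $s$ to $2s'-s$. As $s\cdot C=1$ and $(2s'-s)\cdot C=-1$, this involution is the flop of the curves $C$. By the theorem of A.-M.~Li and Y.~Ruan \cite{LR}, a flop of smooth projective threefolds preserves the Gromov--Witten invariants of all classes outside the span of the flopped curves. Using also the symmetry between $s$ and $s'$, we obtain
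\[
N_{d,d'}=N_{2d'-d,\,d'}\quad(d'\neq0),\qquad N_{d,d'}=N_{d,\,2d-d'}\quad(d\neq0).
\]
Moreover, $N_{d,d'}=0$ if one of the indices is negative.

Let $m=|d-d'|>0$. As long as both indices are positive, these identities let us lower the larger one by $2m$. Hence for $d,d'\geq0$ we get $N_{d,d'}=\nu/m^3$ if $m$ divides $d$, and $N_{d,d'}=0$ otherwise. The remaining pairs $(d,d')=m(j+1,j)$ and $m(j,j+1)$ give $\nu$ times the double sum in $G_\theta$.
\end{proof}

\subsection{The varieties}
We need one family in which all the series $G_{a/p}$ appear. Let $\cM$ be the stack quotient by $S_p$ of the moduli stack of stable genus one curves with $p$ points of weight $1/p$ \cite{Ha}. It is a smooth Deligne--Mumford stack of dimension $p$ over $\QQ$, with projective coarse space. It carries a transverse family of polarized curves, with $D$ the sum of the marked points. For $1\leq a\leq h$, taking $a$ copies of $s$ and $p-a$ copies of $s'$ defines a finite representable morphism $\iota_a\colon\cN\to\cM$.

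\begin{lemma}\label{lem:base}
There are a smooth projective geometrically connected $\QQ$-variety $B_0$ of dimension $p$ and a morphism $B_0\to\cM$ with the following properties.
\begin{itemize}
\item[(a)] The induced family over $B_0$ is transverse.
\item[(b)] Each $S_a=B_0\times_{\cM,\iota_a}\cN$ is a smooth surface with transverse family, and $S_a\to\cN$ has positive degree $2\nu_a$.
\item[(c)] Let $U\subset B_0$ be the locus of smooth curves, and $\VV$ the local system of their first rational cohomology groups. Then $H^1(U,\VV)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the construction of A.~Kresch and A.~Vistoli \cite{KV}. Take a vector bundle $\cE$ on $\cM$ on which all stabilizers act faithfully, for instance the sum of the permutation representation and the direct image of $\cO(3D)$. Let $\mathcal P$ be the $(p+1)$-fold fiber power of $\PP(\cE\oplus\cO)$ over $\cM$. Its coarse space is projective, and its points with nontrivial stabilizer have codimension greater than $p$.

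Let $B_0$ be a general linear section of dimension $p$. It avoids these points and meets every fiber over $\cM$. Bertini's theorem, applied to the strata of $\mathcal P$ and of $\mathcal P\times_{\cM}\cN$ with a fixed number of nodes, gives (a) and (b).

By the Lefschetz theorem for quasi-projective varieties \cite{GM}, $\pi_1(U)$ is the fundamental group of the locus $\cM^\circ\subset\cM$ of smooth curves. This locus is the quotient by $S_p$ of the $(p-1)$-fold fiber power of the universal elliptic curve. We have $H^1(\mathrm{SL}_2(\ZZ),\QQ^2)=0$, because $-1$ acts by $-1$. The first cohomology of a fiber is a sum of standard representations of $S_p$, so it has no invariants. The Leray spectral sequence now gives (c).
\end{proof}

For $k=1,2$ let $\pi\colon Y^{(k)}\to B_0$ be the relative moduli space of stable sheaves. It is smooth over $B_0$ at line bundles. At a sheaf which is not locally free at a node, it has the local equation $xy=f$, where $f$ is the smoothing parameter of that node \cite{CKV}. So $Y^{(k)}$ is smooth and $\pi$ is flat.

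The fibers of $\pi$ are integral in codimension one, so every vertical divisor is a pullback from $B_0$. In particular, the canonical class of $Y^{(k)}$ is a pullback.

\begin{lemma}\label{lem:Y}
There is a rational divisor class $\eta_k$ on $Y^{(k)}$ such that $\pi_*\eta_k=1$, $\pi_*(\eta_k^2)=0$ and
\[
H^2(Y^{(k)},\QQ)=\QQ\eta_k\oplus H^2(B_0,\QQ).
\]
It is relatively ample, and its degrees on vertical curves generate the monoid $\frac1p\ZZ_{\geq0}$. The class $\Gamma_k=\pi_*(\eta_k^{\circ3})\in H^4(B_0)[[q^{1/p}]]$ satisfies
\begin{equation}\label{eq:Gamma}
\int_{S_a}\Gamma_k=\nu_a\bigl(G_{\{ka/p\}}(q)+H(q)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Over $U$, push $D$ forward under $x\mapsto\cO(kx)$, and let $D_k\subset Y^{(k)}$ be the closure. It has degree $p$ on the fibers. Define $\eta_k$ by adding to $D_k/p$ the pullback which makes $\pi_*(\eta_k^2)$ vanish.

Suppose that $y\in H^2(Y^{(k)},\QQ)$ satisfies $\pi_*y=0$ and $\pi_*(y\eta_k)=0$. By Lemma \ref{lem:base}(c) and the Leray spectral sequence, $y$ restricts over $U$ to a pullback. That pullback is zero by the second condition. So $y$ is a combination of vertical divisors, hence a pullback, hence zero. This gives the decomposition of $H^2$, which implies that $\eta_k$ is relatively ample.

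Put $j=\lfloor ka/p\rfloor$. Over $S_a$ consider the map
\[
x\longmapsto\mathcal I_x\otimes\cO\bigl((j+1)s+(k-j)s'\bigr).
\]
On a reducible fiber, it produces the line bundles of multidegrees $(j,k-j)$ and $(j+1,k-j-1)$, and two sheaves which are not locally free. These are exactly the stable sheaves described in the proof of Proposition \ref{prop:singular}. So the map identifies the curve over $S_a$ with $Y^{(k)}\times_{B_0}S_a$.

The line bundles $\cO(ks)$ and $\cO(ks')$ correspond to the points of classes $(j+1-k)s+(k-j)s'$ and $(j+1)s-js'$. Therefore, modulo pullbacks, $\eta_k$ restricts to
\[
(1-\{ka/p\})\,s+\{ka/p\}\,s' .
\]
Formula \eqref{eq:Gamma} follows from Proposition \ref{prop:threefold} and base change. Taking $ka\equiv\pm1\pmod p$ gives a vertical curve of degree $1/p$.
\end{proof}

An abstract algebra does not come with the classes $[S_a]$. We now enlarge the base so that the algebra remembers them.

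Choose vector bundles $V_1,\dots,V_l$ on $B_0$ with $c_1(V_i)=0$, such that each pushforward class $[S_a]\in H^{2p-4}(B_0,\QQ)$ is a polynomial in their Segre classes. This is possible because $[S_a]$ is $\ch_{p-2}$ of the direct image of $\cO_{S_a}$, hence a linear combination of classes $\ch_{p-2}(V)$ of vector bundles. If $L=\det V$, then $\ch_{p-2}(V)$ is a rational combination of $\ch_{p-2}(V\oplus L^{-1})$ and $\ch_{p-2}(L\oplus L\oplus L^{-2})$.

Adding trivial summands, we may assume that $V_i$ has rank $m_i+1$, where
\[
p<m_1<\dots<m_l .
\]
Let $B_1$ be the fiber product of the $\PP(V_i)$ over $B_0$, with hyperplane classes $\xi_i$. Let $B\to B_1$ be a double cover branched along a general member of $|2L_1|$, for a sufficiently ample line bundle $L_1$. All these choices are made over $\QQ$. We define
\[
X^{(k)}=Y^{(k)}\times_{B_0}B,\qquad n=\dim X^{(k)}=p+1+\textstyle\sum_i m_i .
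\]

\begin{lemma}\label{lem:X}
The variety $X^{(k)}$ is smooth and projective, and
\[
H^2(X^{(k)})=\CC\eta_k\oplus\textstyle\bigoplus_i\CC\xi_i\oplus H^2(B_0).
\]
Its canonical class is the pullback of an ample class on $B_1$. The coefficient $\kappa_i$ of $\xi_i$ in $c_1(X^{(k)})$ is nonzero and independent of $k$.
\end{lemma}

\begin{proof}
Smoothness follows from Bertini's theorem. The canonical class is the pullback of $L_1+K_{B_1/B_0}$ plus a fixed class from $B_0$, which gives the last two assertions.

The displayed space is the part of $H^2$ invariant under the covering involution. The anti-invariant part is $H^2_c$ of a local system on the complement of the branch divisor in $Y^{(k)}\times_{B_0}B_1$. This complement is proper, with one-dimensional fibers, over an affine variety of dimension $n-1$. So its cohomology vanishes above degree $n+1$. By Poincar\'e duality, $H^2_c=0$.
\end{proof}

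\subsection{The invariant}
Let $(A,E)$ be a local marked algebra over $\Omega$. Let $\fm$ be its maximal ideal and $e\in\fm$ the nilpotent part of $E$.

\begin{definition}
Suppose that $\dim\fm^n=1$, so that $\Phi(v)=v^n$ is a form of degree $n$ on $\fm$, well defined up to a scalar. A \textit{frame} is a decomposition
\[
\fm=\Omega\eta\oplus\Omega\zeta_1\oplus\dots\oplus\Omega\zeta_l\oplus\fb
\]
such that, writing $v=y\eta+\sum x_i\zeta_i+b$, one has $\Phi=y\,x_1^{m_1}\cdots x_l^{m_l}\,\Psi$, where the form $\Psi$ of degree $p$ satisfies:
\begin{enumerate}
\item $\Psi\equiv P(b)$ modulo $(y,x_1,\dots,x_l)^2$, for a nonzero form $P$ on $\fb$;
\item if $b\in\fb$ and $\partial_bP=0$, then $\partial_b\Psi=0$;
\item $y(e)=0$, $x_i(e)=1$ for all $i$, and $\Psi(e)\neq0$.
\end{enumerate}
Given a frame, let $\psi(x_1,\dots,x_l)$ be the coefficient of $y^2$ in $\Psi|_{b=0}$.
\end{definition}

\begin{lemma}\label{lem:frame}
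Up to a nonzero scalar, $\psi$ does not depend on the frame, and it does not change under $E\mapsto\lambda E+\lambda'$.
\end{lemma}

\begin{proof}
By (1), $\Psi$ is divisible neither by $y$ nor by any $x_i$. So $x_i$ is the unique linear factor of $\Phi$ of multiplicity $m_i$ with $x_i(e)=1$. Up to a scalar, $y$ is the unique linear factor vanishing at $e$.

Rescaling $\eta$ only rescales $\psi$. So we may assume that two given frames have the same $y$, $x_i$, $\fb$ and $\Psi$. Their vectors $\eta,\zeta_i$ then differ by elements $b\in\fb$. These satisfy $\partial_bP=0$ by (1), and hence $\partial_b\Psi=0$ by (2). Thus $\Psi|_{b=0}$ is the same polynomial for both frames.

Finally, replacing $E$ by $\lambda E+\lambda'$ rescales all the $x_i$ by a common factor, and $\psi$ is homogeneous.
\end{proof}

\begin{proposition}\label{prop:algebra}
There are linear functionals $\ell_1,\dots,\ell_h$ with complex coefficients on the space of forms of degree $p-2$ in $x_1,\dots,x_l$, with the following property. For $k=1,2$, over an algebraic closure $\Omega$ of $\Frac R_{X^{(k)}}$, the algebra $A_{X^{(k)}}$ is local, has $\fm^{n+1}=0$, and admits a frame. Up to a common nonzero factor,
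\[
\ell_a(\psi)=G_{\{ka/p\}}(q)+H(q),\qquad 1\leq a\leq h .
\]
\end{proposition}

\begin{proof}
Write $X=X^{(k)}$. By Lemma \ref{lem:X}, an effective class satisfies $c_1(X)\cdot\beta\leq0$, with equality exactly for the vertical classes. A vertical class is determined by its $\eta_k$-degree. So we may write $Q^\beta=q^{\eta_k\cdot\beta}$ for such classes, which identifies $\CC[[q^{1/p}]]$ with a subring of $R_X$.

All the other monomials $Q^\beta t^I$ have negative degree. Hence for homogeneous classes $v,v'$, the product $v\star v'$ equals $v\circ v'$ plus terms of higher cohomological degree. So the algebra is local, with $\fm=H^{\geq2}(X)\otimes\Omega$ and $\fm^{n+1}=0$. We have $\fm^n=H^{2n}(X)\otimes\Omega$, since the $n$-th power of an ample class is nonzero at $Q=0$. For $v\in\fm$ with component $v_2\in H^2(X)\otimes\Omega$, we have $v^{\star n}=v_2^{\circ n}$.

Take $\eta=\eta_k$, $\zeta_i=\kappa_i\xi_i$, and $\fb=(H^2(B_0)\oplus H^{\geq4}(X))\otimes\Omega$. Let $b_0$ be the component of $b\in\fb$ in $H^2(B_0)\otimes\Omega$. The class $\xi_i^{m_i+j}$ pushes forward from $\PP(V_i)$ to the Segre class $s_j(V_i)$. Expand $v_2^{\circ n}/n!$, using the two properties of the vertical product. Up to a nonzero constant we get $\Phi=y\prod_i x_i^{m_i}\cdot\Psi$, where
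\[
\Psi=\int_{B_0}e^{b_0}\cdot\sum_{j\geq1}\frac{y^{j-1}}{j!}\pi_*(\eta_k^{\circ j})\cdot\prod_{i=1}^l\Sigma_i,
\qquad
\Sigma_i=\sum_{j\geq0}\frac{m_i!\,(\kappa_ix_i)^j}{(m_i+j)!}\,s_j(V_i).
\]

We check the three conditions. We have $s_1(V_i)=0$. We also have $\pi_*(\eta_k\circ\eta_k)=0$, because
\[
\int(\eta_k\circ\eta_k)\,\pi^*c=\int\eta_k\,(\eta_k\circ\pi^*c)=\int\eta_k^2\,\pi^*c=0
\]
for every class $c$ on $B_0$. This gives (1), with $P=\int_{B_0}b_0^p/p!$.

If $\partial_bP=0$, then polarization gives $\int b_0\,\omega^{p-2}c=0$ for an ample class $\omega$ and all $c\in H^2(B_0)$. So $b_0=0$ by the hard Lefschetz theorem, which gives (2).

The component of $e$ in $H^2$ is $c_1(X)$, so $y(e)=0$ and $x_i(e)=1$. The number $\Psi(e)$ is a nonzero multiple of the top self-intersection of an ample class on $B_1$. This gives (3).

For this frame, $\psi=\frac16\int_{B_0}\Gamma_k\prod_i\Sigma_i$. Up to nonzero constants independent of $k$, its coefficients are the integrals of $\Gamma_k$ against the products $\prod_is_{j_i}(V_i)$. The classes $\ch_{p-2}(V_i)$ also involve monomials with several factors from the same bundle. To obtain these, we include each bundle $p-2$ times in the list $V_1,\dots,V_l$ before adding the trivial summands, which do not change Segre classes. Then every $[S_a]$ is a linear combination of the products $\prod_is_{j_i}(V_i)$. So there are functionals $\ell_a$, independent of $k$, with $\ell_a(\psi)=\nu_a^{-1}\int_{S_a}\Gamma_k$. We conclude by \eqref{eq:Gamma}.
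\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Part (a) is Corollary \ref{cor:torsion}.

For part (b), we define a $J_1(p)$-valued invariant. Suppose that a local marked algebra $(A,E)$ over $\Omega$ satisfies the following conditions: it has $\dim\fm^n=1$ and admits a frame; the vector $(\ell_a(\psi))$ is nonzero in $W\otimes\Omega$; and the resulting point of $\PP(W)$ equals $\gamma(x)$ for a unique $x\in X_1(p)(\Omega)$. Then we put
\[
\alpha(A,E)=[x-c_1].
\]
In all other cases we put $\alpha(A,E)=0$.

By Lemma \ref{lem:frame}, this is well defined and satisfies Definition \ref{def:invariant}(1). The conditions used are first-order statements about the structure constants and $E$. By quantifier elimination, their truth is unchanged by an embedding of algebraically closed fields. This gives Definition \ref{def:invariant}(2). Let $\mu=\mu_\alpha$ be the homomorphism of Theorem \ref{thm:measure}.

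The series $H(q)$ disappears in $W$. So by Proposition \ref{prop:algebra}, the point of $\PP(W)$ attached to $A_{X^{(k)}}$ is $\gamma(x_k)$. Over $\CC((q^{1/p}))$ the point $x_k$ is nonconstant, so by Lemma \ref{lem:birational} it is the unique preimage. Therefore
\[
\alpha(A_{X^{(k)}})=[x_k-c_1]\in J_1(p)\bigl(\CC[[q^{1/p}]]\bigr).
\]
For such a point, $\spec$ is evaluation at $q=0$. Hence $\mu(X^{(k)})=[c_k-c_1]$, and $\mu([X^{(1)}]-[X^{(2)}])=[c_1-c_2]$.
\end{proof}

\section{Some applications}\label{sec:applications}

We first bound the order of the cuspidal class from below.

\begin{lemma}\label{lem:order}
Let $d$ be the order of $2$ in $(\ZZ/p)^\times/\{\pm1\}$. If $m(c_2-c_1)$ is a principal divisor on $X_1(p)$, then $d$ divides $6m$.
\end{lemma}

\begin{proof}
The automorphism $\sigma=\langle2\rangle$ has order $d$, and $\sigma c_1=c_2$. The group it generates acts freely on the cusps. The stabilizer of a point $(\Lambda,\chi)$ is a subquotient of $\mathrm{Aut}(\Lambda)/\{\pm1\}$. So every orbit has $d$, $d/2$ or $d/3$ elements.

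Suppose that $\dv f=m(c_2-c_1)$. The norm $\prod_{i=0}^{d-1}\sigma^if$ has trivial divisor, so after rescaling $f$ it equals $1$. By Hilbert's Theorem 90, $f=\sigma g/g$ for a rational function $g$. Then $\dv g-mc_1$ is a $\sigma$-invariant divisor of degree $-m$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to embed $(\ZZ/N)^r$ for all $N,r\geq1$. By Bang's theorem on primitive prime divisors of $2^j-1$, there is a prime $p$ modulo which $2$ has order $12N$. Then $p\geq13$ and $d=6N$. The class $[c_1-c_2]$ has finite order $m$ by Theorem \ref{thm:examples}, and $N$ divides $m$ by Lemma \ref{lem:order}.

Carry out the construction of Section \ref{sec:nonvanishing} $r$ times for this $p$, changing $m_l$ so that the dimensions $n_1,\dots,n_r$ are distinct. We get torsion classes $z_1,\dots,z_r\in K_0(\cV_\QQ)/(\LL-1)$ and homomorphisms $\mu_1,\dots,\mu_r$ with $\mu_i(z_i)=[c_1-c_2]$.

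The two algebras attached to $z_j$ are local and satisfy $\fm^{n_j}\neq0=\fm^{n_j+1}$. So $\dim\fm^{n_i}\neq1$ for $i\neq j$, and $\mu_i(z_j)=0$. Hence the subgroup generated by the $z_i$ over $\CC$ surjects onto $(\ZZ/m)^r$.

Any relation among the $z_i$ in $K_0(\cV_K)/(\LL-1)$ holds over a finitely generated subfield of $K$, and therefore over $\CC$. So the finite group generated by the $z_i$ over $K$ also surjects onto $(\ZZ/N)^r$. Every quotient of a finite abelian group is isomorphic to one of its subgroups, which finishes the proof.
\end{proof}

Recall that the motivic Serre invariant of a smooth, separated, quasi-compact rigid variety over $K((t))$ is the class in $K_0(\cV_K)/(\LL-1)$ of the special fiber of a weak N\'eron model \cite{LS}.

\begin{corollary}
For every $N\geq1$ there is such a rigid variety whose motivic Serre invariant has order exactly $N$.
\end{corollary}

\begin{proof}
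Modulo $\LL-1$ one has $[\mathbb A^1]=1$ and $[\mathbb A^1\setminus\{0,1\}]=-1$. So every element of $K_0(\cV_K)/(\LL-1)$ is the class of a smooth equidimensional variety $Y$. Choose an element of order $N$ by Theorem \ref{thm:main}, and take the generic fiber of the $t$-adic completion of $Y\otimes_KK[[t]]$.
\end{proof}

\end{document}
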